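\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\mathrm{e}}

\title[Singular loops]{Singular loops in a Riemannian $n$-manifold have codimension $n-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimension $n\geq 3$, curve shortening flow does not preserve embeddedness and can form cusps. We show that, in any closed Riemannian $n$-manifold, the loops that form a singularity other than a round point have codimension $n-2$. Thus every loop in a generic family with at most $n-3$ parameters either shrinks to a round point or flows smoothly forever and subconverges to closed geodesics. This fails for $n-2$ parameters. With no parameters, it is a generic version of Grayson's theorem in all higher dimensions. We also bound the codimension of each kind of singularity.

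The blow-up of a cusp is a line with multiplicity, and the tip of the cusp is infinitely far away in the blow-up. The main point is that each tip contributes just one unstable direction to the dynamics.
\end{abstract}

\maketitle

\section{Introduction}

A closed curve in a Riemannian manifold $M^n$ moves by curve shortening flow, or CSF, if its velocity is its curvature vector. This is mean curvature flow in dimension one, and its fixed points are the closed geodesics. On a closed surface, Grayson, \cite{G}, building on Gage-Hamilton, \cite{GH}, showed that an embedded curve either shrinks to a point or flows forever with curvature tending to zero. When $n\geq 3$, embeddedness is lost and other singularities occur, \cite{Al}. The usual remedy, due to Altschuler-Grayson, \cite{AG}, and used by Perelman, \cite{P}, is to abandon the flow in $M$ and to flow a nearby curve in $M\times\SS^1$.

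A different approach is to use the dynamics of the flow to show that most initial data avoid the bad singularities. Colding-Minicozzi, \cite{CM1}, \cite{CM2}, \cite{CM3}, proved that nearly every hypersurface near a closed shrinker other than the sphere leaves it and never returns. For embedded surfaces in $\RR^3$, the generic singularities are now known, \cite{CCMS}, \cite{CCS}, \cite{BK}, \cite{Sz}, \cite{DHS}. That theory rests on the avoidance principle and on multiplicity one, and both fail in higher codimension.

Throughout, $M$ is a closed Riemannian manifold, a Euclidean space, or a product of the two. Let $\cI$ be the space of smooth immersions $\SS^1\to M$ with the $C^\infty$ topology. A property is \emph{generic} if it holds on a residual set. We call $f\in\cI$ \emph{regular} if its flow either shrinks to a round point, meaning that all tangent flows are multiplicity one circles, or exists for all time. In the second case, the flow subconverges smoothly to closed geodesics, \cite{G}, \cite{MC}.

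Our main result is that whole families can be made regular, up to a sharp number of parameters:

\begin{Thm}\label{t:family}
Let $n\geq 3$. If $P$ is a compact manifold of dimension at most $n-3$, then every curve in a generic smooth family $P\to\cI$ is regular. On the other hand, there is a non-empty open set of families $\SS^{n-2}\to\cI$, each containing a curve that is not regular.
\end{Thm}

Taking $P$ to be a point gives:

\begin{Thm}\label{t:one}
If $n\geq 3$, then a generic closed curve in $M$ either shrinks to a round point or flows smoothly for all time and subconverges to closed geodesics. In particular, a generic non-contractible curve never becomes singular.
\end{Thm}

For $M=\RR^n$, this is a conjecture that Ilmanen, \cite{I}, attributes to Huisken and Hamilton. The closest earlier result is due to Q. Sun, \cite{S1}, \cite{S2}, who showed that a curve in $\RR^n$ can be perturbed \emph{in $\RR^{n+2}$} so that it shrinks to a round point. See \cite{BS} for piecewise flows in the plane. In contrast to Theorem \ref{t:one}, cusps form for an open set of immersed plane curves, \cite{An2}.

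Both theorems come from a bound for the codimension of each kind of singularity. We say that $\cS\subset\cI$ has \emph{codimension at least $c$} if, for each compact manifold $P$, possibly with boundary, and each $s\geq0$ with $s>\dim P-c$, a generic family $\phi:P\to\cI$ has $\mathcal H^s(\phi^{-1}(\cS))=0$. For $s=0$, this means that the family misses $\cS$.

We will see that a singularity is modeled either on a closed shrinker or on a \emph{zigzag}. A zigzag consists of $m$ nearly coincident straight strands joined by $k$ long thin fingers, with $m=k+1$, or with $m=k\geq2$ if the whole curve disappears. A cusp has $m=2$ and $k=1$.

\begin{Thm}\label{t:codim}
Let $n\geq2$. The curves whose flow, at its first singular time,
\begin{enumerate}
\item is modeled on a closed shrinker other than the embedded circle have codimension at least $2n-2$;
\item has a doubled arc have infinite codimension;
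\item has a zigzag with $m$ strands and $k$ fingers have codimension at least $m(n-1)+k-(n+1)$.
\end{enumerate}
\end{Thm}

The terms are defined precisely in the next section. In (3), each strand can be displaced in $n-1$ directions and each finger can be delayed, while the singular point has only $n+1$ space-time coordinates with which to compensate.

Comparing the separation of nearby flows with the size of the set of possible singular points is an idea used by Chodosh-Mantoulidis-Schulze, \cite{CMS}. Producing unstable directions near a singularity from perturbations of the initial data goes back to Sun-Xue, \cite{SX}; see also \cite{Sz}. The new ingredients are the analysis of the linearized flow at the tips, a substitute for Sturm's theorem in curved spaces, and an induction where the result for cusps in $M\times\RR^3$ is used to treat longer zigzags in $M$.

\section{Proof of generic regularity}\label{s:generic}

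Let $\gamma_t$, $0\leq t<T(f)$, be the maximal CSF starting at $f$, with arclength $s$, unit tangent $\TT$ and curvature vector $\kappa$. Arcs are intervals in the parameter circle, so different arcs may cross in $M$. A function $v$ is \emph{caloric} if $v_t=v_{ss}$. The normal variation of a family of flows is a \emph{Jacobi field}, i.e., a solution of
\begin{equation}
\nabla^\perp_tV=\nabla_s^\perp\nabla_s^\perp V+\langle V,\kappa\rangle\kappa+R(V,\TT)\TT\,.
\end{equation}
For example, $\kappa$ is a Jacobi field. If $c_M$ bounds the curvature of $M$, then weakly
\begin{equation}\label{e:kato}
(\partial_t-\partial_s^2-c_M)\,|V|\leq \frac{\langle V,\kappa\rangle^2}{|V|}\leq|\kappa|^2|V|\,.
\end{equation}
We call $\int|V|\,ds$ the \emph{mass} of $V$. Since $\partial_t\,ds=-|\kappa|^2ds$,
\begin{equation}\label{e:L1}
\e^{-c_Mt}\int|V|\,ds\quad\text{is non-increasing.}
\end{equation}
This is the infinitesimal form of the area estimates in \cite{AG}, \cite{P}. In particular, the total curvature is bounded on finite time intervals.

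A \emph{ramp}, \cite{AG}, is a curve $(\gamma,z)$ in $M\times\RR$ with $\gamma$ periodic, $z_u>0$ and $z(u+2\pi)=z(u)+\zeta$. It is a closed curve in $M\times\RR/\zeta\mathbf Z$. Ramps flow smoothly for all time: $z_s$ is a positive solution of
\begin{equation}\label{e:scalar}
\varrho_t=\varrho_{ss}+|\kappa|^2\varrho\,,
\end{equation}
so \eqref{e:kato} bounds $|\kappa|/z_s$. The \emph{small lift} of a curve has $z=\zeta u/2\pi$ with $\zeta$ very small. As $\zeta\to0$, its flow converges smoothly to the flow in $M$ for as long as the latter is smooth.

If the endpoints of an arc are close, we join them by the short geodesic and define the \emph{area} $A$ of the arc to be the infimum of the areas of Lipschitz disks spanning this loop. Under a homotopy, $A$ changes by at most the area swept out.

The next proposition describes the singularities. It is proven in Appendix \ref{s:structure}. Three local estimates that are used throughout are in Appendix \ref{s:local}.

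\begin{Pro}\label{p:structure}
Suppose that $T(f)<\infty$ and $x\in M$. Shift time so that $T(f)$ becomes $0$, use normal coordinates at $x$, and set $r=\sqrt{-t}$. As $t\to0$, one of the following holds:
\begin{itemize}
\item[(a)] $\gamma_t/r$ smoothly approaches the set of rotations of one closed shrinker.
\item[(b)] There is $N\geq0$ so that, in any large fixed ball, $\gamma_t/r$ consists of $N$ arcs, the \emph{strands}, each smoothly approaching the set of lines through $0$.
\end{itemize}
In case (b), cut the curve at the point of each strand nearest to $0$. This gives $N$ \emph{connecting arcs}. Those that shrink to $x$ are the \emph{fingers}, and a maximal chain of $k\geq1$ consecutive fingers is a \emph{zigzag}. Then:
\begin{enumerate}
\item A strand that is adjacent to no finger extends to a fixed neighborhood of $x$ as a graph that is smooth up to time $0$.
\item The tangents at the two ends of a finger become opposite, its total curvature tends to $\pi$, and $A/r^2\to\pi$.
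\item If a zigzag is not the whole curve, then its two outer half-strands, the \emph{tails}, extend nearly radially to the boundary of a fixed ball and converge smoothly away from $x$. Their total curvature in $B_R$ tends to $0$ as $R,t\to0$.
\end{enumerate}
\end{Pro}

Suppose that (a) holds nowhere. By (1) there is at least one finger, and by (2) and \eqref{e:L1} there are finitely many in all. We say that $f$ has a \emph{doubled arc} if, near some point with no fingers and $N\geq2$, all the strands have the same limit at time $T(f)$. A point with no fingers and $N=1$ is a \emph{guard}.

If $f$ has no doubled arc, then every subarc of a limiting tail contains a guard. Indeed, pass to a subarc with no fingers and choose a point on it where $N$ is least. All strands through this point must then contain the nearby part of the tail, so $N=1$.

\subsection{A criterion for codimension}

Give pairs $(f,x)$ with $T(f)<\infty$ the topology induced by $f$ and the space-time point $X=(x,T(f))$. Fix a pair $(f_0,x_0)$ and $h\in(0,T(f_0))$, and let $\Gamma_0$ be the flow of $f_0$ at time $T(f_0)-h$. For a nearby pair, the flow of $f$ at time $T(f)-h$ is the normal exponential graph over $\Gamma_0$ of a field $\Psi(f)$.

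Given $\theta\in(0,1]$ and a finite dimensional space $\cV$ of smooth normal fields on $\Gamma_0$, we say that two pairs $(f,x)$ and $(f',x')$ are \emph{$\epsilon$-aligned} if
\begin{equation}\label{e:aligned}
\|\Psi(f')-\Psi(f)-v\|_{C^{10}}+\dist(X,X')^\theta\leq\epsilon\,|v|\quad\text{for some }v\in\cV\setminus\{0\}\,.
\end{equation}

\begin{Lem}\label{l:criterion}
Let $\cB$ be a set of pairs. Suppose that for each $(f_0,x_0)\in\cB$ there are $h$, a $K$-dimensional space $\cV$, $\epsilon>0$, and a neighborhood in $\cB$ that contains no two $\epsilon$-aligned pairs. Then the projection of $\cB$ to $\cI$ has codimension at least $K-(n+1)/\theta$.
\end{Lem}

\begin{proof}
By backward uniqueness for the adjoint equation, \cite{LM}, the values on $\Gamma_0$ of Jacobi fields defined from time $0$ are dense in $L^2$. Applying this at a slightly earlier time and using smoothing, they are dense in $C^{10}$. In an exponential chart of $\cI$ at $f_0$, choose $K$ variations whose Jacobi fields approximate a basis of $\cV$, and let $\Pi$ be a continuous projection onto their span.

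The graph function of the flow at time $T-h$ is a $C^1$ function of $(f,T)\in C^j\times\RR$ with values in $C^{10}$, if $j$ is large. If the approximation is good enough, then the hypothesis implies that
\begin{equation}\label{e:holder}
|\Pi(f-f')|\leq C\left(\dist(X,X')^\theta+\|(1-\Pi)(f-f')\|_{C^j}\right)
\end{equation}
for all pairs in a smaller neighborhood in $\cB$. Countably many such neighborhoods cover $\cB$, so it suffices to treat one. Take its closure in the variables $(f,X)$. This preserves \eqref{e:holder}, and its projection $\cS$ is closed because $X$ ranges over a compact set.

Let $\phi$ be a $d$-parameter family in the chart. By \eqref{e:holder}, the set of $(p,a)$ with $a$ in the range of $\Pi$ and $\phi(p)+a\in\cS$ is covered by $C\delta^{-d-(n+1)/\theta}$ balls of radius $\delta$. By slicing, if $s\geq0$ and $s>d+(n+1)/\theta-K$, then $\mathcal H^s((\phi+a)^{-1}(\cS))=0$ for almost every $a$. For a general family, add $\chi(p)\,a$, where $\chi$ is a cutoff equal to one near $\phi^{-1}(\cS)$. Thus the families with $\mathcal H^s(\phi^{-1}(\cS))=0$ are dense. They form a $G_\delta$ since $\phi^{-1}(\cS)$ is compact and upper semicontinuous in $\phi$.
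\end{proof}

Lower bounds for codimension pass to countable unions, so we are free to divide $\cB$ into countably many pieces before applying the lemma.

\subsection{Closed shrinkers and doubled arcs}

The first part of Theorem \ref{t:codim} uses the hyperbolicity behind \cite{CM2}, \cite{CM3}, in the form of Simon's three interval argument, \cite{Si}.

\begin{proof}[Proof of Theorem \ref{t:codim} (1)]
By \cite{AL}, the shrinker $\Sigma$ is planar and locally convex with rotation index at least two, and there are countably many such $\Sigma$ up to rotation. The linearization $L$ of the rescaled flow is self-adjoint in the Gaussian $L^2$ norm. Let $\mathcal L$ be the drift Laplacian on $\Sigma$.

On multiples of the planar normal $\nu$, we have $L=\mathcal L+|\kappa|^2+\frac12$. The two components of $\nu$ have eigenvalue $\frac12$ and at least four zeros, so Sturm oscillation gives at least five positive eigenvalues. In each of the other $n-2$ directions, $L=\mathcal L+\frac12$. The planar coordinates are in the kernel and have at least four zeros, so there are at least three positive eigenvalues. Thus $L$ has $K\geq3n-1$ positive eigenvalues. Fix $a>0$ smaller than all of them.

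Let $\cB$ consist of the pairs whose rescaled flow is $\eta$-close in $C^{20}$ to a rotation of $\Sigma$ at all times after $T(f)-h$. Here $\eta$ is small and $h$ is a small rational. Let $\cV$ be the span of the positive eigenfunctions, transplanted to $\Gamma_0$, and let $\theta=1$.

Suppose that two nearby pairs are $\epsilon$-aligned. Rescale each flow about its own singular point, using normal coordinates that depend smoothly on the center. Write the second as the graph of $w(\tau)$ over the first, where $r^2=h\,\e^{-\tau}$. While it is small, $w$ solves a linear parabolic system with coefficients close to those of $\partial_\tau-L$ and a source bounded by $C\dist(x,x')$. If $\eta$ and then $\epsilon$ are small, it follows from \eqref{e:aligned} that
\begin{equation}\label{e:grow}
\|w(\tau+1)\|\geq \e^a\|w(\tau)\|>0\quad\text{and}\quad\dist(x,x')\leq\eta\,\|w(\tau)\|
\end{equation}
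at $\tau=0$. Both rescaled flows have speed $O(\eta)$. Hence \eqref{e:grow} forces $\|w\|=O(\eta)$ on $[\tau,\tau+2]$.

For small $\eta$, \eqref{e:grow} at $\tau$ implies \eqref{e:grow} at $\tau+1$. Otherwise, normalizing and letting $\eta\to0$ gives a solution of $w_\tau=Lw$ with $\|w(0)\|\leq\e^{-a}$, $\|w(1)\|=1$ and $\|w(2)\|\leq\e^a$. By the equality case of Cauchy-Schwarz, $a$ would be an eigenvalue. Thus $w$ grows exponentially and stays bounded, which is absurd. Lemma \ref{l:criterion} gives codimension at least $3n-1-(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:codim} (2)]
Shift time for each flow so that it is singular at $0$. Dividing into countably many pieces and scaling, we may assume the following. In a fixed coordinate ball $B_5$ with nearly Euclidean metric, and for $t\in[-h_0,0)$, each flow consists of $N\geq2$ graphs $g_j$ over the $x_1$-axis with small $C^{10}$ norm and the same limit at $t=0$. The equation then gives
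\begin{equation}\label{e:tsquare}
|g_i-g_j|\leq C\,t^2\,.
\end{equation}
Fix any $K$-dimensional space of smooth maps $\varphi:(-1,1)\to\RR^{n-1}$ with compact support, and then choose $h$ small. Let $\cV$ consist of the variations that move $g_1$ by $\varphi$, and let $\theta=1$.

Suppose that two nearby pairs are $\epsilon$-aligned, with $v$ corresponding to $\varphi$, and set $\delta=\|\varphi\|_{L^1}$. Starting at time $-h$, flow the small lifts of the graphs of $(1-\sigma)\Psi(f)+\sigma\Psi(f')$, $0\leq\sigma\leq1$. By \eqref{e:L1}, their Jacobi fields have mass at most $C\delta$. Cut each curve where its strands cross $\{x_1=0\}$, and let $t_1$ be the first time that one of the resulting arcs lies over $\overline{B_3}$ for some $\sigma$. Until then, Lemma \ref{l:flat} shows that the strands remain graphs with small slope in $B_{3/2}$.

We claim that $t_1\geq-C_1\delta$, if there is such a time at all. The arc in question stays near the axis and cannot cross $\{x_1=0\}$, so its two ends have opposite orientations. Let $Q:M\to M$ be a Lipschitz map that projects $\overline{B_3}$ to the axis and is the identity outside $B_4$. Applying $Q$ to the corresponding arcs for all $\sigma$ gives a homotopy of closed loops of area at most $C\delta$, and one of these loops lies on the axis.

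For the flow of $f$, \eqref{e:tsquare} shows that both the arc and its image under $Q$ differ from the arc cut off at $\partial B_4$ by a strip of area $O(t_1^2)$. So this arc has area $A(t_1)\leq C\delta+Ct_1^2$. But it persists until time $0$, and Lemma \ref{l:area} gives $A'\leq-2+c_MA$, so $A(t_1)\geq|t_1|$. Since $h$ is small, the claim follows.

Up to time $t_*=-2C_1\delta$, the functions $\partial_\sigma g_j$ therefore solve linear parabolic systems with uniformly smooth coefficients. Their $L^1$ norms are at most $C\delta$ and their initial $C^3$ norms are at most $C_K\delta$, where $C_K$ depends on the chosen space. By interior estimates, they change by at most $C_Kh\,\delta$ on $[-1,1]$. For $h$ and $\epsilon$ small, the values of $g_1-g_2$ at time $t_*$ for $f$ and for $f'$ thus differ by at least $\delta/2$ in $L^1$. By \eqref{e:tsquare}, both are $O(\delta^2)$. This is a contradiction in a small neighborhood. Since $K$ is arbitrary, Lemma \ref{l:criterion} completes the proof.
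\end{proof}

\subsection{Proof of the main theorems}

The key is the next proposition, which will be proven in Section \ref{s:zigzag}.

\begin{Pro}\label{p:zigzag}
For each $\alpha\in(0,1)$, the curves that have no doubled arc and have a zigzag with $m$ strands and $k$ fingers have codimension at least $m(n-1)+k-\frac{n+1}{1-\alpha}$.
\end{Pro}

Letting $\alpha\to0$ and using part (2) gives part (3) of Theorem \ref{t:codim}.

\begin{proof}[Proof of Theorem \ref{t:family}]
By Proposition \ref{p:structure}, a curve that is not regular falls under (1) or (3) of Theorem \ref{t:codim}. All of these codimensions are at least $n-2$, giving the first claim.

For the second, let $\lambda=(\lambda_1,\lambda')\in\RR\times\RR^{n-2}$ and set
\begin{equation}
f_\lambda(u)=\big(\cos u,\ \sin2u+(2+\lambda_1)\sin u,\ \lambda'\sin u\big)\,.
\end{equation}
On $\SS^1\times\{|\lambda|\leq1\}$, the only zero of $\partial_uf_\lambda$ is at $(\pi,0)$, and it is nondegenerate. So the curves with $|\lambda|=1$ are immersed and their tangent map $\SS^1\times\SS^{n-2}\to\SS^{n-1}$ has odd degree. Scale this family into a small coordinate ball of $M$. Any nearby family also has odd degree, and its flows stay in the ball and become singular in finite time.

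Suppose that they all shrink to round points. The circle has entropy less than two. By the monotonicity formula, \cite{Hu}, a curve close enough to a small round circle therefore stays embedded for as long as it exists. A partition of unity now gives continuous times $t(\lambda)$ at which all of the curves are embedded.

For embedded curves, the tangent map is homotopic through chords to the direction of $\gamma(u+\pi)-\gamma(u)$. This descends to a map $(\RR/\pi\mathbf Z)\times\SS^{n-2}\to\mathbf{RP}^{n-1}$ with the same degree mod two. The generator of $H^1(\mathbf{RP}^{n-1};\mathbf Z_2)$ pulls back to a class from the circle factor, whose square is zero. As $n\geq3$, the degree is even, a contradiction.
\end{proof}

\section{The proof of Proposition \ref{p:zigzag}}\label{s:zigzag}

We will join two aligned flows by a path of flows and keep straightening the path as the scale decreases. The flows along the path need not be singular, so we first isolate the properties that they share with a zigzag.

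Let $\tilde M$ be a rescaling of $M\times\RR^l$, $l\leq4$, with normal coordinates at a point $0$. Fix $m$, $k$ and a bound $K_0$ for the total curvature. Let $R\geq1/\eta$ be such that $\tilde M$ is $\eta$-close to Euclidean at scale $R$. By this we mean that, after scaling by $1/R$, the injectivity radius is at least $10$ and the curvature and its first ten derivatives are at most $\eta$.

Consider a CSF of closed curves or ramps in $\tilde M$ for $t\in[-1,-\rho^2]$, where $\rho\leq\frac12$, and write $r=\sqrt{-t}$. Let $I(t)\subset B_{3R}$ be a continuous family of arcs with endpoints outside $B_R$ if $m=k+1$, and the whole curve if $m=k$. Let $u_1(t)<\dots<u_m(t)$ be continuous \emph{marked points} in $I(t)$. The \emph{fingers} $F_1,\dots,F_k$ are the arcs between consecutive marked points, and the rest of $I$ forms the \emph{tails}. Let $A_i$ be the area of $F_i$ and $\ell_i=\max_{F_i}|x|$.

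We call the flow an \emph{$\eta$-zigzag} if there is a unit vector $e(t)$ with $|e'|\leq r^{-2}$ so that at all times:
\begin{itemize}
\item[(Z1)] $\gamma(u_j)\perp e$, \ $|\gamma(u_j)|<\eta\,r$ \ and \ $|\TT(u_j)-(-1)^je|<\eta$.
\item[(Z2)] $\int_I|\kappa|<\pi k+\eta$.
\item[(Z3)] $A_i>r^2$.
\end{itemize}

\begin{Lem}\label{l:shape}
As $\eta\to0$, uniformly over all $\eta$-zigzags and all times, $\ell_i/r\to\infty$, each finger has total curvature $\pi+o(1)$, and the tails have total curvature $o(1)$. For any fixed $\lambda<1$, the part of $F_i$ in $B_{\lambda\ell_i}$ consists of two arcs of total curvature $o(1)$.
\end{Lem}

\begin{proof}
By (Z1), each finger has total curvature at least $\pi-C\eta$, so (Z2) gives the claims about whole fingers and tails. The tangent of a finger traces a path of length $\pi+o(1)$ between nearly antipodal points. It is therefore within $o(1)$ of $\pm e\cos\varphi+e_2\sin\varphi$, where $e_2\perp e$ is a unit vector and $\varphi$ increases from $0$ to $\pi$.

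Let $L$ be the length of the finger. By (Z3), $L\geq r/C$, so the ends are $o(L)$ apart and $\int\sin\varphi\,ds=o(L)$. Hence the finger is within $o(L)$ of a line and $A_i=o(L^2)$. Now (Z3) gives $L/r\to\infty$. Since $\varphi$ is monotone, it is $o(1)$ on an initial arc and $\pi-o(1)$ on a final arc, each of length $L/2-o(L)$. The arc between them carries total curvature $\pi-o(1)$, leaving $o(1)$ for the rest.
\end{proof}

By the maximum principle, each $\ell_i$ is decreasing. Near the marked points, the flow consists of graphs with small slope. Thus, for $t\geq-\frac12$, these strands are smoothly close to a static line at scale $r$, and the marked points have speed at most $C/r$. For small $\eta$, Lemma \ref{l:area} gives
\begin{equation}\label{e:Aprime}
A_i'\leq-2\quad\text{for }t\geq-\tfrac12\,.
\end{equation}

\subsection{The linear estimate}

For a Jacobi field $V$ on $I$, define
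\begin{align}
\|V\|_*&=\sup\Big\{D^{-1-\alpha}\int_{I(t)\cap B_D}|V|\ \Big|\ -1\leq t\leq-\rho^2,\ D\geq\sqrt{-t}\Big\}\,,\\
\mu_i(V)&=\sup_{c\in\RR}\Big(|c|-\int_{F_i(-\rho^2)}|V-c\,\kappa|\Big)_+\,.
\end{align}
The number $\mu_i$ detects whether $V$ ends up as a time translation of the $i$-th finger.

Let $\chi_i$ denote any cutoff at time $-1$ that is supported in $F_i\setminus B_{\ell_i/4}$ and equals one on $F_i\setminus B_{\ell_i/2}$. We call $V$ \emph{admissible} if:
\begin{itemize}
\item[(A1)] For $t\in[-1,-\frac14]$, $I\cap B_{1/\eta}$ is $\eta$-close in $C^5$ to $m$ copies of a static line.
\item[(A2)] At time $-1$, $V=\sum c_i\,\chi_i\,\kappa+W$ with $c_i\in\RR$ and $|W|\leq10\,\|V\|_*$. On each strand in $B_{1/\eta}$, $W$ is within $\eta\,\|V\|_*$ of a constant vector.
\item[(A3)] $\int_{I(t)}|V|\leq\eta\,R^{1+\alpha}\,\|V\|_*$ for all $t$.
\end{itemize}

\begin{Pro}\label{p:linear}
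There are $\eta_0$ and $C$, depending only on $n,m,K_0,\alpha$, so that every admissible Jacobi field on an $\eta$-zigzag with $\eta\leq\eta_0$ satisfies
\begin{equation}\label{e:linear}
\|V\|_*\leq C\Big(\rho^{-\alpha}\sum_j|V(u_j,-\rho^2)|+\rho^{-1-\alpha}\sum_i\mu_i(V)\Big)\,.
\end{equation}
\end{Pro}

The proof is by blow-up. Its main step is the next lemma, which says that a fast moving tip turns any Jacobi field into a multiple of $\kappa$. No curvature bound at the tip is needed.

Consider a sequence of $\eta$-zigzags with $\eta\to0$, each dilated by a factor $1/D$ with $D\leq R$. Fix a finger $F$ in each and write $\ell$ for its $\ell_i$. We use only times when $\ell$ lies in a fixed compact subset of $(0,\infty)$. By Lemma \ref{l:shape}, these times tend to $0$. Write $U\approx U'$ if $U-U'\to0$ in $L^1(F\setminus B_\delta)$ for every $\delta>0$.

In a small annulus, $F$ consists of two graphs with small slope, so Lemma \ref{l:locality} gives:
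\begin{itemize}
\item[($\star$)] If Jacobi fields, or solutions of \eqref{e:scalar}, have bounded mass on $F$ and are $\approx0$ at one time, then they are $\approx0$ at later times.
\end{itemize}

\begin{Lem}\label{l:absorb}
Let $t_1<t_2<t_3$ be times with $\ell(t_1)=6$, $\ell(t_2)=4$ and $\ell(t_3)\to\ell_0\in(0,2)$. Suppose that the Jacobi fields $V$ have bounded mass on $F$ and that their mass on $F\cap B_5$ at time $t_1$ tends to zero. Then $V(t_3)\approx c\,\kappa(t_3)$ for bounded constants $c$.
\end{Lem}

\begin{proof}
Multiply all Jacobi fields, including $\kappa$, by $\e^{-c_M(t-t_1)}$. This factor tends to one and removes $c_M$ from \eqref{e:kato}, and we suppress it. Let $\sS$ be the evolution of Jacobi fields on the closed curve and $\sP$ the evolution by \eqref{e:scalar}. Then $\sP$ preserves positivity and integrals, and $|\sS U|\leq\sP|U|$.

Let $J_1=F\setminus B_5$ at time $t_1$ and $J_2=F\setminus B_3$ at time $t_2$. Both are arcs. Set $\varrho=\sP|\kappa(t_1)|\geq|\kappa|$. Outside any small fixed ball, $\varrho$ has mass at most $\pi+o(1)$ on $F$ by Lemma \ref{l:locality}, while $|\kappa|$ has mass at least $\pi-o(1)$. Therefore
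\begin{equation}\label{e:defect}
\Delta:=\varrho-|\kappa|\geq0\quad\text{and}\quad\Delta\approx0\,.
\end{equation}

\emph{Step 1: Mixing.} We claim that if $\varrho_0$ has bounded mass and is supported in $J_i$ at time $t_i$, then
\begin{equation}\label{e:mix}
\sP\varrho_0\approx\Big(\frac1\pi\int\varrho_0\Big)\varrho\quad\text{at time }t_{i+1}\,.
\end{equation}
By ($\star$) and \eqref{e:defect}, we may subtract a multiple of $\varrho\,1_{J_i}$ and assume that $\int\varrho_0=0$. Then $\varrho_0=\partial_sv_0$ with $v_0$ supported in $J_i$, and $\sP\varrho_0=\partial_sv$, where $v$ is the caloric extension of $v_0$. By the coarea formula, it suffices to treat the case where $v_0$ is the indicator function of a subarc of $J_i$.

In that case, Sturm's theorem, \cite{An1}, shows that $v$ has one local maximum, so $\int|v_s|\leq2\max v$. Choose a function $\Theta\geq0$ with bounded Hessian that is one on $J_i$ and vanishes on $B_4$ if $i=1$ and on $B_2$ if $i=2$. Restrict it to $F$ and extend it by zero. Then $\Theta+C(t-t_i)$ is supercaloric, and $\Theta\equiv0$ on the curve at time $t_{i+1}$. Hence $\max v\leq C(t_{i+1}-t_i)\to0$, giving \eqref{e:mix}.

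By ($\star$), $V\approx\sS(V1_{J_1})$. By \eqref{e:mix} and \eqref{e:defect}, at time $t_2$ this field is bounded by $C|\kappa|$ up to an error $\approx0$. After truncating, dividing by a constant and using ($\star$) again, we may assume that $V(t_2)$ is supported in $J_2$ and has the form
\[
V(t_2)=z\,\kappa+U\,,\qquad|z|\leq1,\quad U\perp\kappa,\quad|U|\leq|\kappa|\,.
\]
From now on, $\sS$ and $\sP$ start at $t_2$. Let $\nu$ be a unit normal field with $\kappa=|\kappa|\,\nu$.

\emph{Step 2: The part parallel to $\kappa$.} Set $Y_\pm=\sS(\frac{1\pm z}2\kappa)$ and $\varrho_\pm=\sP(\frac{1\pm z}2|\kappa|)$. Then $|Y_\pm|\leq\varrho_\pm$, $Y_++Y_-=\kappa$ and $\varrho_++\varrho_-\leq\varrho$. It follows that $0\leq\varrho_\pm-\langle Y_\pm,\nu\rangle\leq\Delta$, and so
\[
|Y_\pm-\varrho_\pm\nu|^2\leq2\varrho_\pm\big(\varrho_\pm-\langle Y_\pm,\nu\rangle\big)\leq2\,\varrho\,\Delta\,.
\]
Cauchy-Schwarz and \eqref{e:defect} give $\sS(z\kappa)\approx\sP(z|\kappa|)\,\nu$. By \eqref{e:mix}, this is $\approx c\,\kappa$ at time $t_3$.

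\emph{Step 3: The part orthogonal to $\kappa$.} Set $Y=\sS U$ and fix $\epsilon>0$. Since $|\kappa\pm\epsilon U|\leq(1+\epsilon^2)|\kappa|$ at time $t_2$, we have $|\kappa\pm\epsilon Y|\leq(1+\epsilon^2)\varrho$ afterwards. Taking the component along $\nu$ gives
\[
|\langle Y,\nu\rangle|\leq G:=\Delta/\epsilon+\epsilon\,\varrho\,.
\]
By \eqref{e:kato}, $G$ is a supersolution of \eqref{e:scalar}, and $(\partial_t-\partial_s^2)|Y|\leq|\kappa|^2G$. Thus $|Y|-G$ is subcaloric and $|Y|\leq G+v$, where $v$ is the caloric extension of $|U|$.

Let $\varphi$ be the square of a smooth cutoff that is one on $B_2$ and zero outside $B_3$. Restrict it to $F$ and extend it by one. Since $\int v$ is non-increasing,
\[
\frac d{dt}\int v\,\varphi=\int v\,\big(\mathrm{Hess}_\varphi(\TT,\TT)+2\langle\nabla\varphi,\kappa\rangle-|\kappa|^2\varphi\big)\leq C\int v\leq C\,.
\]
We have $v\varphi=0$ at time $t_2$ and $\varphi\equiv1$ at time $t_3$, so $\int v(t_3)\to0$. Letting $\epsilon\to0$ slowly gives $Y(t_3)\approx0$.
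\end{proof}

\begin{proof}[Proof of Proposition \ref{p:linear}]
If not, then there is a sequence with $\eta\to0$ and $\|V\|_*=1$ for which the bracket in \eqref{e:linear} tends to zero. Choose a time $t_*$ and a radius $D$ where the quotient defining $\|V\|_*$ is at least $\frac12$. By (A3), $D/R\to0$.

Dilate so that $D=1$ and normalize $V$ so that still $\|V\|_*=1$. The time interval becomes $[t_-,t_+]$ with $-1\leq t_*\leq t_+$. Moreover, $|V(u_j,t_+)|\to0$ and $\mu_i(V)\to0$. Pass to a subsequence so that $t_\pm\to T_\pm\in[-\infty,0]$.

\emph{Step 1: Negative times.} Suppose that $T_-<0$. At negative times, the strands converge to a static line. On each strand, $V$ converges to a solution $v$ of the heat equation with
\begin{equation}\label{e:morrey}
\int_{-\lambda}^\lambda|v(\cdot,t)|\leq\lambda^{1+\alpha}\quad\text{for }\lambda\geq\sqrt{-t}\,.
\end{equation}
This solution is constant. For $T_-=-\infty$, this is Liouville's theorem, since $\alpha<1$. For finite $T_-$, it follows from (A1), (A2) and uniqueness.

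The constant is zero. If $T_+=0$, then use \eqref{e:morrey} with $\lambda\to0$ and $\alpha>0$. If $T_+<0$, then use $V(u_j,t_+)\to0$. Hence $V\to0$ in $L^1_{loc}$, uniformly on compact sets of negative times. Near a finite $T_-$, the uniformity comes from Lemma \ref{l:locality}.

\emph{Step 2: Away from the tips.} Take any bounded sequence of times $t$. We claim that the mass of $V(t)$ on $F_i\cap B_\lambda$ tends to zero if $\lambda<\liminf\ell_i(t)$, and that the same holds on the tails for every $\lambda$.

By Step 1, we may assume that $t\to0$. The mass in $B_\delta$ is at most $\delta^{1+\alpha}$, so it suffices to consider annuli. If $T_-<0$, then start at a time $-h$, with $h$ small and fixed, where the mass on the annulus tends to zero by Step 1. If $T_-=0$, then start at $t_-$, where the same is true by (A2). Indeed, $W\to0$ since $D\to\infty$ and $\alpha>0$. If $\chi_i$ meets the annulus, then $\|V\|_*=1$ bounds $c_i$, and the total curvature in the annulus tends to zero.

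From the starting time until $t$, the curve in the annulus consists of graphs with small slope by Lemma \ref{l:shape}. They are graphs over fixed segments by the barrier (B2) of Appendix \ref{s:local}. By Lemma \ref{l:locality}, the mass increases by at most $Ch$. Letting $h\to0$ gives the claim.

\emph{Step 3: The tips.} By Step 2 and the choice of $t_*$, there is a finger $F$ with $\ell(t_*)\to\ell_0\leq1$ on which $V(t_*)$ has mass at least $\frac1{3k}$. Since $\|V\|_*=1$, we have $\ell_0>0$.

We have $V(t_*)\approx c\,\kappa$ for bounded $c$. If $\ell(t_-)$ is bounded, then this follows from (A2) and ($\star$). Otherwise, it follows from Step 2 and Lemma \ref{l:absorb}. The masses of $V$ and $\kappa$ on $F\cap B_\delta$ tend to zero for small $\delta$, so in fact $\int_F|V-c\,\kappa|\to0$. In particular, $|c|$ is bounded away from zero.

Fix a small $\lambda>0$. By ($\star$) and Step 2, $\int_F|V-c\,\kappa|\to0$ remains true until either $\ell=\lambda$ or $t=t_+$. In the first case, $\pi|c|\leq\lambda^{1+\alpha}+o(1)$. In the second, $|c|\leq\mu_i(V)+o(1)$. Both are contradictions.
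\end{proof}

\subsection{Proof of Proposition \ref{p:zigzag}}

We prove the proposition for all $M$ at once. We first treat $k=1$. We then treat $k\geq2$ by induction on the total number $q$ of fingers at all points. Thus, when $k\geq2$, we may assume:
\begin{itemize}
\item[(H)] In $M\times\RR^3$, the set $\cS$ of curves that have a zigzag with one finger, or that have between $1$ and $q-1$ fingers in all, has codimension at least $n+1\geq3$.
\end{itemize}
The two cases differ only in how singularities are avoided along paths, so we treat them together. We will check the hypothesis of Lemma \ref{l:criterion} with $K=m(n-1)+k$ and $\theta=1-\alpha$.

\emph{Step 1: Uniform pieces.} Restrict to flows with total curvature at most $K_0/2$. Fix $\eta$ small enough for the results above, and then fix $\eta'\ll\eta$. Constants $C$ will not depend on $\eta'$ or on any later choice. By Proposition \ref{p:structure}, we may restrict to the set $\cB$ of pairs where, for fixed rational $r_1$ and $r_2$:
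\begin{itemize}
\item For $r\leq r_1$, each strand of $\gamma_t/r$ is $\eta'$-close in $C^5(B_{10})$ to a line through $0$. For each finger, the end tangents are opposite to within $\eta'$ and $|A/r^2-\pi|\leq\eta'$.
\item At $r=r_1$, the fingers lie in $B_{r_2}$ and the other connecting arcs leave $\overline{B_{r_2}}$.
\end{itemize}
By the second condition, nearby pairs in $\cB$ have the same pattern of fingers.

Fix $(f_0,x_0)\in\cB$ and a zigzag at $x_0$ of the given type. Choose $R_0$ so small that $M$ is $\eta$-close to Euclidean at scale $R_0$ and that the tails eventually have total curvature less than $\eta/4$ in $B_{3R_0}$. If $m=k+1$, then choose a guard on each tail at distance about $\frac32R_0$, and let $I$ be the arc between transversal hyperplanes through the guards.

Choose $h$ very small and scale so that $h=1$. Then $R=R_0/\sqrt h$ is large, $1\ll\ell_i\ll R$, and $\Gamma_0$ has length $O(R)$. Shift time for each flow in $\cB$ so that it is singular at $0$.

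Any flow that starts near $\Gamma_0$ at time $-1$ remains a single graph near each guard while (Z1) holds, by Lemma \ref{l:flat}. It then satisfies (Z2), by Lemma \ref{l:locality} applied to $|\kappa|$, or by \eqref{e:L1} if $m=k$.

\emph{Step 2: A family of flows.} Let $\psi_j$ be a cutoff on the $j$-th strand of $\Gamma_0$ that is one in $B_{2/\eta}$ and zero outside $B_{3/\eta}$. Let $\cV$ be spanned by the $k$ fields $\chi_i\kappa$ and the $m(n-1)$ fields $\psi_j\,b^\perp$, where $b$ is a constant vector orthogonal to the direction of the zigzag. We add extra coordinates $z$ as follows:
\begin{itemize}
\item If $k=1$, then $\tilde M=M\times\RR$ and $z=\xi+\zeta\,c(u)$ with $\xi\in\RR$ and $\zeta>0$. Here $c'>0$, $c(u+2\pi)=c(u)+1$, and $c$ is very close to $0$ on the support of $\psi_1$ and to $1$ on the support of $\psi_2$. These curves are ramps.
\item If $k\geq2$, then $\tilde M=M\times\RR^3$ and $z=\sum\psi_j\,b_j$ with $b_j\in\RR^3$.
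\end{itemize}
A parameter $p$ consists of an element $a\in\cV$ and the parameters for $z$. In both cases, there are $\tilde K=m(\dim\tilde M-1)+k$ parameters.

Suppose that two pairs near $(f_0,x_0)$ are $\epsilon$-aligned, and write $\Psi(f')-\Psi(f)=v+E$. Let $\gamma^p$ be the flow that starts at time $-1$ at the graph of
\begin{equation}
\Psi(f)+a+\frac{\langle a,v\rangle}{|v|^2}\,E
\end{equation}
with extra coordinates $z$. The parameters $p_0=(0,0)$ and $p_1=(v,0)$ give the flows of $f$ and $f'$. Center the coordinates at $x$, and let $-e(t)$ be the direction of the first strand of the flow of $f$ at its point nearest to $x$.

There is a ball $\cP$ about $0$ so that, if $\epsilon$ and the neighborhood are small, then for $p\in\cP$ the Jacobi field $V$ of any variation $\dot p$ is admissible on each interval where $\gamma^p$ is an $\eta$-zigzag, and
\begin{equation}\label{e:pdot}
|\dot p|\leq C'\,\|V\|_*\,.
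\end{equation}
Here $C'$ depends on $\Gamma_0$, but not on $\epsilon$. To see this, note that at time $-1$ the mass in $B_1$ bounds the constant vectors on the strands. The mass in $B_{2\ell_i}$ then gives $|c_i|\leq C\ell_i^{1+\alpha}\|V\|_*$. This yields \eqref{e:pdot} and (A2), while (A1) holds by continuity.

The total initial mass is $O(\max\ell_i^{1+\alpha}+R)\,\|V\|_*=o(R^{1+\alpha})\,\|V\|_*$ as $h\to0$, so (A3) follows from \eqref{e:L1} when $k\geq2$. When $k=1$, the field $V$ changes by $\dot\zeta\,\partial_z^\perp$ over a period. In that case, apply Lemma \ref{l:locality} to one period with collars at a guard. The supremum in time, $\Lambda$, of the mass of this period is at most the initial mass of three periods plus $O(R^{-2})(\Lambda+|\dot\zeta|R)$. This again gives (A3).

Next choose $\rho_0$ with $C'\rho_0^{1-\alpha}$ much smaller than the radius of $\cP$. Set
\begin{equation}\label{e:rhostar}
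\rho_*=(\epsilon\,|v|)^{1/\theta}/\eta'\,,\quad\text{so that}\quad\dist(x,x')\leq\eta'\rho_*\,.
\end{equation}
We take the neighborhood, and hence $|v|$, small compared with all of these choices. In particular, $\rho_*<\rho_0/2$.

Finally, we make a change that is so small that its effect on $\gamma^{p_0}$ and $\gamma^{p_1}$ up to time $-\rho_*^2$ is negligible. If $k=1$, then we give $p_0$ and $p_1$ a tiny positive $\zeta$. If $k\geq2$, then we use (H) to perturb the family so that the set $Z$ of parameters whose initial curve is in $\cS$ has
\begin{equation}\label{e:Z}
\mathcal H^{\tilde K-2}(Z)=0\,.
\end{equation}

\emph{Step 3: Coordinates at scale $\rho$.} Let $\Omega$ be the open set of $(p,\rho)$, with $p\in\cP$, where $\gamma^p$ is smooth on $[-1,-\rho^2]$ and satisfies (Z1) and (Z3). The marked points are continued from time $-1$. Let $\Omega'$ be the subset where (Z1) holds with $\eta/2$ and $A_i\geq2r^2$. Trivialize $e^\perp$ by a smooth orthonormal frame and define a locally Lipschitz map on $\Omega$ by
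\begin{equation}
\Phi_\rho(p)=\Big(\rho^{-1}\gamma^p(u_j,-\rho^2)\,,\ \rho^{-2}A_i(-\rho^2)\Big)\in(e^\perp)^m\times\RR^k=\RR^{\tilde K}\,.
\end{equation}

Suppose that $p',p''\to p$ and set $\delta=|p''-p'|$. Suppose also that $(p''-p')/\delta\to\dot p$ and $(\Phi_\rho(p'')-\Phi_\rho(p'))/\delta\to y$. We claim that the Jacobi field of $\dot p$ satisfies
\begin{equation}\label{e:inverse}
\|V\|_*\leq C\rho^{1-\alpha}|y|\,.
\end{equation}
First, $V(u_j)$ is the normal part of the variation of the marked point, so $|V(u_j,-\rho^2)|\leq C\rho\,|y|$.

Next, given $c$, compare $F_i$ for $p''$ at time $-\rho^2$ with $F_i$ for $p'$ at time $-\rho^2+c\,\delta$. The closing geodesics have length at most $C\eta\rho$, so these loops are joined by a homotopy of area at most
\[
\delta\Big(\int_{F_i}|V-c\,\kappa|+C\eta\,|c|+C\rho^2|y|\Big)+o(\delta)\,.
\]
By \eqref{e:Aprime}, their areas differ by at least $\delta(2|c|-\rho^2|y|)-o(\delta)$. Hence $\mu_i(V)\leq C\rho^2|y|$, and Proposition \ref{p:linear} gives \eqref{e:inverse}.

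By \eqref{e:pdot} and \eqref{e:inverse}, $\Phi_\rho$ is locally bi-Lipschitz. The same argument with $\rho$ varying shows that this is locally uniform in $\rho$. By invariance of domain, $(p,\rho)\mapsto(\Phi_\rho(p),\rho)$ is a local homeomorphism on $\Omega$.

When $k\geq2$, we also need that $\Phi$ extends to a locally Lipschitz map on the closure of $\Omega'\cap\{\rho\geq\rho_*\}$. Given nearby $p$ and $p'$ in this set, flow the small lifts of the segment between them. By \eqref{e:L1} and interior estimates, the marked points, their tangents and the areas change at rate $O(|p-p'|)$ for as long as these flows are $\eta$-zigzags. The constant may depend on $\rho_*$. If $|p-p'|$ is small, then they remain $\eta$-zigzags, giving the Lipschitz bound in $p$. The bound in $\rho$ follows from the bounds for the speed of the marked points and for the total curvature.

\emph{Step 4: Straightening paths.} Since the neighborhood is small, the segment from $p_0$ to $p_1$ lies in $\Omega'$ at $\rho=\rho_0$, and its image under $\Phi_{\rho_0}$ has speed at most $\eta'$. The flow of $p_0$ satisfies (Z1) with $C\eta'$ in place of $\eta$, down to $\rho_*$.

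Let $\rho_1\geq\rho_*$ be any number with $(p_1,\rho_1)\in\Omega$. By Step 1 and \eqref{e:rhostar}, for $\rho\in[\rho_1,\rho_0]$ both $\Phi_\rho(p_0)$ and $\Phi_\rho(p_1)$ are within $C\eta'$ of $(0,\pi,\dots,\pi)$. So there is a Lipschitz family of paths $y_\rho(\sigma)$ from $\Phi_\rho(p_0)$ to $\Phi_\rho(p_1)$, with speed at most $C\eta'$, where $y_{\rho_0}$ is the image of the segment. We need one further property.
\begin{itemize}
\item If $k=1$, then the gap $z(u_2)-z(u_1)$ is positive at the endpoints and along $y_{\rho_0}$. This defines a half-space in $\RR^{\tilde K}$, and we choose all of the paths in it.
\item If $k\geq2$, then we add $\sigma(1-\sigma)(\rho_0-\rho)\,w$ to $y_\rho(\sigma)$ for a small $w\in\RR^{\tilde K}$. By \eqref{e:Z} and the Lipschitz extension, for almost every $w$ we have $y_\rho(\sigma)\neq\Phi_\rho(p)$ whenever $0<\sigma<1$, $\rho<\rho_0$, $p\in Z$ and $(p,\rho)\in\overline{\Omega'}$.
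\end{itemize}

Lift $y_\rho$ to paths $p_\rho$ from $p_0$ to $p_1$, starting with the segment and decreasing $\rho$. For as long as the lift exists, \eqref{e:pdot} and \eqref{e:inverse} give, for almost every $\sigma$,
\begin{equation}\label{e:speed}
\|V\|_*\leq C\eta'\rho^{1-\alpha}\quad\text{and}\quad|\partial_\sigma p_\rho|\leq C\,C'\eta'\rho^{1-\alpha}\,.
\end{equation}
The second bound keeps the paths well inside $\cP$. By interior estimates, the first gives $r^{-1}|V|+|\nabla_sV|\leq C\eta'$ at the marked points for $-\frac12\leq t\leq-\rho^2$. Integrating from $p_0$, we see that (Z1) holds with $C\eta'<\eta/2$. The choice of $y_\rho$ gives $A_i(-\rho^2)\geq3\rho^2$, and then \eqref{e:Aprime} gives $A_i\geq2r^2$. For $t\leq-\frac12$, these conditions hold on all of $\cP$ if $\cP$ is small. Thus the lift stays in $\Omega'$.

We claim that every limit point $(p,\rho)$ of the lift lies in $\Omega$. It suffices to show that $\gamma^p$ is smooth up to time $-\rho^2$. If $k=1$, then $\zeta$ is at least the gap, which is bounded below along the paths $y_\rho$. So $\gamma^p$ is a ramp, and the claim follows.

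If $k\geq2$, then suppose that $\gamma^p$ becomes singular by time $-\rho^2$. By \eqref{e:speed}, the limit point corresponds to some $\sigma\in(0,1)$, so $p\notin Z$. The flow does not shrink to a point and is smooth near the marked points. Each $F_i$ has total curvature less than $\frac32\pi$ and the tails have small total curvature. By Proposition \ref{p:structure}, any zigzag of $\gamma^p$ in $I$ has exactly one finger.

Outside $I$, there are at most $q-k$ fingers. Indeed, enclose each of the other zigzags of $f_0$ between guards, as in Step 1. If such a zigzag has $k'$ fingers, then for $h$ and $\cP$ small the total curvature of $\gamma^p$ between its guards stays below $\pi(k'+\frac12)$. On the remaining arcs, $|\kappa|$ is small at time $-1$ and stays small at the guards, so it stays small by the maximum principle.

Hence either $\gamma^p$ has a zigzag with one finger, or it has between $1$ and $q-k$ fingers in all. In both cases $p\in Z$. This contradiction proves the claim.

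The lift therefore stays in a compact subset of $\Omega$ and exists down to $\rho_1$. In particular, $(p_1,\rho_1)\in\Omega'$. By continuity, we can take $\rho_1=\rho_*$. Now \eqref{e:rhostar} and \eqref{e:speed} give
\begin{equation}
|v|=|p_1-p_0|\leq C\,C'\eta'\rho_*^{1-\alpha}\leq C\,C'\epsilon\,|v|\,.
\end{equation}
For small $\epsilon$, this contradicts $v\neq0$. Thus there are no $\epsilon$-aligned pairs, and Lemma \ref{l:criterion} gives the proposition.\qed

\appendix

\section{Three local estimates}\label{s:local}

In a small ball, the squared distance to the center is convex with bounded Hessian. The maximum principle gives two barriers:
\begin{itemize}
\item[(B1)] An arc in a small ball stays in the ball for as long as its endpoints do. More generally, every space-time component of the part of the flow outside the ball reaches back to the initial time.
\item[(B2)] During a time $h$, an arc stays within $C\sqrt h$ of the union of its initial position and the paths of its endpoints.
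\end{itemize}
Graphs with bounded slope satisfy interior estimates of all orders. Indeed, $g_t=a\,g_{xx}+O(1)$ with $a$ scalar, so De Giorgi-Nash applies to each component of $g_x$, and Schauder theory does the rest, \cite{L}.

The first lemma is a form of pseudolocality; cf.\ theorem $1.5$ in \cite{INS}.

\begin{Lem}\label{l:flat}
Given $\delta>0$, there is $\epsilon>0$ so that the following holds if the ambient manifold is $\epsilon$-close to Euclidean at scale $R$. Let $O$ be a union of components of the preimage of $B_R(y)$ under a CSF on $[t_0,t_1]$, where $t_1-t_0\leq\epsilon R^2$. Suppose that, at time $t_0$, $O$ is a single arc that is $\epsilon$-close to a diameter in scale invariant $C^1$. Then, at all times, its part in $B_{R/2}(y)$ is a single arc that is $\delta$-close to this diameter.
\end{Lem}

\begin{proof}
By the local monotonicity formula, the Gaussian density ratios of $O$ at points of $B_{3R/4}(y)$ at time $t$, on scales up to $\sqrt{t-t_0}$, are at most $1+o(1)$ as $\epsilon\to0$. White's theorem, \cite{W}, says that such a density bound for a smooth proper flow implies $|\kappa|\leq C/\sqrt{t-t_0}$. Any limit at scale $\sqrt{t-t_0}$ is then a flow of density one that starts at a line parallel to the diameter, so it is this line. Hence the slope is small. The lemma follows from (B2) and continuity in $t$.
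\end{proof}

The second lemma says that mass cannot cross a straight piece of the curve quickly. A \emph{collar} is a graph with slope at most one over a fixed segment of length $\lambda$, in a ball where the metric is close to Euclidean.

\begin{Lem}\label{l:locality}
Suppose that for $t\in[t_0,t_0+h]$, $h\leq\lambda^2$, an arc $J$ begins and ends with a collar. Let $J^-$ be $J$ without the outer halves of the collars. If $\varrho\geq0$ is a subsolution of \eqref{e:scalar} with mass at most $\Lambda$ on the collars, then
\begin{equation}
\int_{J^-}\varrho(t)\leq\int_J\varrho(t_0)+C\Lambda\,h/\lambda^2\,.
\end{equation}
\end{Lem}

\begin{proof}
Scale so that $\lambda=1$. The solution on $J$ with the same initial values and zero boundary values has non-increasing mass. Subtracting it and taking the positive part, we may assume that $\varrho(t_0)=0$.

On a collar, write $\varrho\,ds=w\,dx$. Then $w_t\leq(a\,w_x+b\,w)_x$ with $a$, $1/a$ and $b$ bounded. Extend $w$ by zero to earlier times. Its space-time integral is at most $\Lambda h$. The mean value and Caccioppoli inequalities, \cite{L}, bound $\sup w$ and the space-time $L^2$ norm of $w_x$ by $C\Lambda h$ away from the ends of the collar. Now integrate the inequality against a cutoff that is one on $J^-$.
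\end{proof}

The third lemma adapts the estimate of Hamilton, \cite{Ha}, and Perelman, \cite{P}, for spanning disks.

\begin{Lem}\label{l:area}
Suppose that the endpoints of an arc of a CSF are at a small distance at most $d$ and move smoothly with speed at most $\sigma$. Suppose also that the tangents at the endpoints are opposite to within an angle $\beta$. If the area $A$ is finite, then it is locally Lipschitz and
\begin{equation}
-\int|\kappa|-C\sigma d\leq A'\leq-\pi+\beta+C\sigma d+c_MA\,.
\end{equation}
\end{Lem}

\begin{proof}
The lower bound is the rate at which the loop sweeps out area. For the upper bound, first consider a smooth embedded loop moving with velocity $Y$. It bounds a least area branched minimal disk that is smooth up to the boundary, \cite{Mo}, \cite{HH}. If $\nu$ is the inner conormal, then Gauss-Bonnet gives $\int\langle\kappa,\nu\rangle\geq2\pi-c_MA$, since branch points contribute with the favorable sign. Moving the disk by an extension of $Y$ and using the first variation formula gives
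\[
A'\leq-\int\langle Y,\nu\rangle\leq-2\pi+c_MA+\int|Y^\perp-\kappa|\,.
\]

For an arc with parameter $u\in[0,1]$, add the coordinates $(\epsilon u,\epsilon u^2)$, close up with a geodesic, and round the two corners. This gives embedded loops in $M\times\RR^2$. In the limit, the last integral is at most $C\sigma d$ plus the two exterior angles, whose sum is at most $\pi+\beta$. Integrate in time and let $\epsilon\to0$.
\end{proof}

\section{The structure of singularities}\label{s:structure}

In $\RR^n$, the number of critical points of a linear function on the curve cannot increase. This fails in a curved space. The next lemma shows that it is eventually true for almost every linear function.

By Nash's theorem, a bounded region of $M$ containing the flow embeds isometrically in a Euclidean space. Composing with a Clifford torus, we may take the image to lie in a round sphere in some $\RR^D$. Let $v$ be a standard Gaussian vector in $\RR^D$.

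\begin{Lem}\label{l:sturm}
If $T(f)<\infty$, then for almost every $v$ the zeros of $\langle\TT,v\rangle$ are all simple for $t$ close to $T(f)$. The number of zeros is bounded at all times by an integrable function of $v$.
\end{Lem}

\begin{proof}
Let $\mathbf k=\TT_s$ be the Euclidean curvature vector and $\mathrm{II}$ the second fundamental form of $M$. Since the curve lies in a sphere, $|\mathbf k|$ is bounded below. Set $g=\langle\TT,v\rangle$. From $\partial_t\gamma=\mathbf k-\mathrm{II}(\TT,\TT)$, we get
\[
g_t=g_{ss}+|\kappa|^2g+\mathcal E\,,\qquad|\mathcal E|\leq C\,|\mathbf k|\,|v|\,.
\]
The vectors $\TT$ and $\mathbf k$ are orthogonal and non-zero. By Sard's theorem, $0$ is a regular value of $(g,g_s)$ for almost every $v$. The Jacobian at a zero is $|g_t\,g_{ss}|$. A pair of zeros of $g$ is created there if $g_t\,g_{ss}<0$, and is destroyed otherwise.

At a creation, $|g_t\,g_{ss}|\leq\mathcal E^2$. The density of the Gaussian vector $(g,g_s)$ at $0$ is $1/(2\pi|\mathbf k|)$. By the coarea (Kac-Rice) formula, the expected number of creations is at most $C\iint|\mathbf k|\,ds\,dt$, which is finite by \eqref{e:L1}.

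The expected number of zeros on any arc is $\frac1\pi\int|\mathbf k|$, \cite{Mi}. So the initial number of zeros plus twice the number of creations is an integrable bound. When it is finite, there are finitely many creations and destructions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:structure}]
\emph{Step 1: The two cases.} We begin with White's $C^1$ blow-up argument; see section $2$ of \cite{S2}. The monotonicity formula, \cite{Hu}, \cite{W}, bounds the length of $\gamma_t/r$ in each ball and shows that its Gaussian length converges. It also gives \emph{good times}, meeting every interval $[t,(1-o(1))t]$, along which $\kappa+x^\perp/2\to0$ in $L^2_{loc}$ on $\gamma_t/r$.

At good times, the arcs subconverge in $C^1_{loc}$ to complete shrinking curves. These are planar, and each is either a line through $0$ or bounded, \cite{AL}. If a limit is bounded, then the length bound shows that it is closed and is the limit of the whole curve.

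By \cite{AL}, there are finitely many closed shrinkers, up to rotation, with a given bound on total curvature. They lie in some ball $B_{R_*}$. If $\gamma_t/r\subset B_{2R_*}$ at a late good time, then (B1) puts it in $B_{4R_*}$ at the good times before $t/2$, and compactness puts it back in $B_{2R_*}$. So if one limit is closed, then all are. In this case, $\int|\kappa|^2$ is bounded on $\gamma_t/r$ at good times. The standard energy estimates give smooth bounds at all late times. Since the set of limits is connected, (a) holds.

Otherwise, all limits are lines, and their number $N$ is the Gaussian density. Fix a large $K$ and consider $B_{Kr}$ between a late good time $t$ and a good time near $t/2$. By (B2), each strand at the second time lies in a component that contained a strand at the first time. By (B1), components do not split. As the numbers of strands agree, no two strands merge. Lemma \ref{l:flat} and interior estimates give (b). They also give (1), since a strand adjacent to no finger has its own component in a fixed ball.

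\emph{Step 2: Connecting arcs are straight.} Let $\ell(t)$ be the maximum distance from $x$ on a connecting arc. By (b), $\ell/r\to\infty$. We claim that, as $\lambda\to0$:
\begin{itemize}
\item[(S)] If $t\geq-\lambda^2$ and $\ell(t)\geq2\lambda$, then in $B_{3\lambda}$ the arc is within $o(\lambda)$ of the two rays that it followed at time $-\lambda^2$. Near $\partial B_\lambda$, it consists of two graphs over these rays with slope $o(1)$.
\end{itemize}
Up to time $-\epsilon\lambda^2$, this follows from (b). After that, the first statement follows from (B2). By (B1), a space-time path outside $B_{3\lambda/2}$ separates the two halves of the arc. Hence Lemma \ref{l:flat} applies to each half in a ball of radius $\lambda/2$ centered on $\partial B_\lambda$, giving the second statement.

For a finger, there is a time when $\ell=2\lambda$. At that time, its part outside $B_\lambda$ joins the two rays while staying within $o(\lambda)$ of them. So the rays agree up to $o(1)$, and the end tangents become opposite.

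\emph{Step 3: Total curvature.} Fix $v$ as in Lemma \ref{l:sturm}, and normalize it to be a unit vector. At late times, the critical points of $\langle\gamma-x,v\rangle$ move along finitely many smooth paths. Along a path of local minima, the derivative of the value is at least $-C$. If such a path lies in a given finger at times tending to $0$, then the value tends to $0$, and so it is at most $C|t|$. Thus, after some time $t(v)$, all local minima on the finger have value at most $Cr^2$.

Fix $\delta>0$ and a late time $t>t(v)$. Let $e$ be the direction of the ray of the finger at scale $r=\sqrt{-t}$, and suppose that $\langle e,v\rangle\geq\delta$. There are no critical points in $B_r$. By (S), none cross $\partial B_r$ before the time $t'$ when $\ell=2r$, so their number outside $B_r$ is constant until $t'$. At time $t'$, we have $\langle\gamma-x,v\rangle\geq\delta r/2$ on this part of the finger. It therefore has no local minimum, and so exactly one critical point. The case $\langle e,v\rangle\leq-\delta$ is symmetric.

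The remaining $v$, those with $|\langle e,v\rangle|<\delta$ or $t(v)\geq t$, have small measure. The integrable bound in Lemma \ref{l:sturm} and the formula from \cite{Mi} now show that the total curvature of the finger tends to $\pi$. Its length tends to zero, so the Euclidean and intrinsic total curvatures agree in the limit, and $A\to0$. Lemma \ref{l:area} then gives $A/r^2\to\pi$, proving (2).

For a tail, (S) holds at all small scales $\lambda\geq r$. This gives the radial extension and the smooth convergence. Since the total curvature is bounded, the direction of the ray at scale $\lambda$ converges as $\lambda\to0$. So the tangent of the tail in $B_R$ is uniformly close to one vector when $R$ and $|t|$ are small. Then $\langle\TT,v\rangle$ has no zeros there, except for a set of $v$ of small measure. The integrable bound gives (3).
\end{proof}

\end{document}
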